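\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\miss}{\operatorname{miss}}

\title{A Polylogarithmic Error Term for the Chromatic Index of\\ Latin Squares and Steiner Triple Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{Latin square} of order $n$ cannot be split into fewer than $n$ partial transversals, and it is conjectured that $n+2$ always suffice. The companion problem for designs asks us to split a \emph{Steiner triple system} on $n$ points into matchings. Here $(n-1)/2$ matchings are necessary, and three more are conjectured to be enough when $n>7$. We prove both conjectures up to an additive $O(\log^{53}n)$. The proof borrows an idea from stochastic online sorting (Kalavas, Platanos and Tolias; STACS 2026): a single overflow area is replaced by a geometrically shrinking hierarchy, in which the imbalance of a phase is cancelled before it can accumulate. The best previous error term known to us was polynomial, namely $O(n^{2/3-1/100})$, due to (Kang, K\"uhn, Methuku and Osthus; J.~London Math.\ Soc.\ 2023).
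\end{abstract}

\section{Introduction}

In the \emph{Hypergraph Edge Coloring Problem} we must color the edges of a hypergraph $H$ so that every color class is a matching. The least possible number of colors is the \emph{chromatic index} $\chi'(H)$. If the maximum degree is $\Delta$, then $\Delta$ colors are necessary, and for graphs Vizing's theorem says that one more is enough. Much less is known for $3$-uniform hypergraphs that are \emph{linear}, meaning that two edges share at most one vertex. Pippenger and Spencer~\cite{PS} proved $\chi'(H)=(1+o(1))\Delta$. Molloy and Reed~\cite{MR} obtained $\Delta+O(\Delta^{2/3}\log^4\Delta)$. Kang, K\"uhn, Methuku and Osthus~\cite{KKMO} lowered the error to $O(\Delta^{2/3-1/100})$ when $\Delta$ is not too small compared with the number of vertices. To the best of our knowledge, this is the strongest bound available even for the two classical families below.

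\paragraph{Latin Squares.}
A Latin square of order $n$ is an $n\times n$ array in which each of $n$ symbols appears once in every row and once in every column. A \emph{partial transversal} is a set of cells with distinct rows, columns and symbols. Viewing each cell as a triple (row, column, symbol) gives an $n$-regular linear hypergraph whose matchings are the partial transversals. Cavenagh and Kuhl~\cite{CK} and Besharati, Goddyn, Mahmoodian and Mortezaeefar~\cite{BGMM} conjectured that its chromatic index is at most $n+2$. The addition table of a cyclic group of even order has no transversal of size $n$, so this bound would be best possible.

\paragraph{Steiner Triple Systems.}
A Steiner triple system of order $n$ is a family of triples on $n$ points that covers every pair exactly once. It is a linear hypergraph, regular of degree $(n-1)/2$. Meszka, Nedela and Rosa~\cite{MNR} conjectured that its chromatic index is at most $(n-1)/2+3$ for $n>7$. Systems that need more than the trivial number of colors are constructed in~\cite{BCHW}.

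\subsection{Our Contributions}

One randomized construction, Algorithm~1, handles both families and brings the error term down from polynomial to polylogarithmic.

\begin{theorem}\label{thm:latin}
The cells of every Latin square of order $n$ can be partitioned into $n+O(\log^{53}n)$ partial transversals.
\end{theorem}

\begin{theorem}\label{thm:sts}
Every Steiner triple system of order $n$ has chromatic index at most $(n-1)/2+O(\log^{53}n)$.
\end{theorem}

These theorems rule out a polynomial second-order term in either problem. They fall short of the conjectured additive constants, which we do not obtain. We have not optimized the exponent $53$.

\subsection{Technical Overview}

\paragraph{From One Backyard to a Hierarchy.}
The semi-random method produces color classes that miss a polynomial number of vertices. A natural remedy is to set aside a random set of edges, a \emph{backyard}, and use it to enlarge the classes. This leads to a trade-off. A small backyard runs out, while a large one must itself be colored in the end, at a polynomial loss.

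Kalavas, Platanos and Tolias~\cite{KPT} overcame the same trade-off in stochastic online sorting. They use a sequence of geometrically shrinking subarrays, each of which takes the overflow of the one before. At every phase boundary they resize the new buckets to cancel the imbalance that has built up. Errors therefore do not compound, and a polynomial cost becomes polylogarithmic.

We take this architecture from them. We fix nested random edge sets $P_0\supseteq P_1\supseteq\cdots$ of geometrically decreasing density. Phase $j$ draws most of its edges from outside $P_j$ and uses $Q_j=P_j\setminus P_{j+1}$ as its backyard. What remains of $Q_j$ becomes ordinary material for later phases. When the uncolored degree is $d$, each new class misses only $(n/d)\operatorname{polylog}n$ vertices. Summed over all classes, this is $n\operatorname{polylog}n$ misses.

\paragraph{Building a Color Class.}
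We start with a sparse random set of backyard edges, the \emph{seeds}, and extend it to a nearly perfect matching by the Molloy--Reed theorem. We then enlarge the matching along alternating paths. This step follows the strategy of Keevash, Pokrovskiy, Sudakov and Yepremyan~\cite{KPSY} for finding one large transversal: a random matching, together with the edges through a few uncovered vertices, has strong expansion. We need a version that works when the backyard has only polylogarithmic degree and earlier classes have already consumed part of it.

\paragraph{Cancelling the Imbalance.}
The enlargement step controls how many vertices are missed, but not which ones. A few vertices could fall far behind, and this would ruin the later, sparser phases. We cannot resize anything, so we recolor instead. A move involving two colors removes one miss from a chosen vertex, at the price of a constant number of misses at vertices that can afford them. The move uses edges that are already colored, so it has many options even when few uncolored edges remain.

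\subsection{Other Related Work}

\paragraph{Single Transversals.}
Every Latin square has a partial transversal of size $n-O(\log^2n)$ by Hatami and Shor~\cite{HS}, and one of size $n-O(\log n/\log\log n)$ by~\cite{KPSY}. Montgomery~\cite{Mon} reached $n-1$ for large $n$. These results concern one color class. By averaging, at least half of the classes in Theorem~\ref{thm:latin} have size $n-O(\log^{53}n)$.

\paragraph{Decompositions.}
Bowtell and Montgomery~\cite{BM} showed that almost every Latin square decomposes into $n$ transversals. Our bounds are weaker but hold for every square. Gould and Kelly~\cite{GK} give further bounds on the chromatic index of hypergraphs with larger codegrees.

\paragraph{Shrinking Reserves.}
Nested random reserves also underlie iterative absorption in design theory; see~\cite{Min}. Our construction uses no absorbers and is not required to exhaust any layer.

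\section{General Algorithmic Framework}

Throughout, $H$ is a Latin square or a Steiner triple system of sufficiently large order $n$, identified with its set of edges. For a Latin square, $V_1,V_2,V_3$ are the rows, columns and symbols, and $\Delta=n$. For a triple system, $V_1=V_2=V_3$ is the point set, and $\Delta=(n-1)/2$.

In both cases $H$ is linear and $\Delta$-regular, has at most $3n$ vertices, and satisfies $n/3\le\Delta\le n$. Any two distinct vertices from two of $V_1,V_2,V_3$ lie in exactly one edge, whose third vertex belongs to the remaining set. For $F\subseteq H$, $X\subseteq V_i$ and $Y\subseteq V_{i'}$ with $i\ne i'$, let $e_F(X,Y)$ count the pairs $(x,y)\in X\times Y$, $x\neq y$, whose edge is in $F$.

The \emph{holes} of a matching are the vertices it does not cover. For a proper partial coloring with $t$ colors, $\miss(v)$ is the number of these colors absent at $v$. Thus $v$ lies in $\Delta-t+\miss(v)$ uncolored edges. Our parameters are
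\[
L=\lceil\log_2n\rceil,\qquad \kappa=L^{-8},\qquad \eta=L^{-9},\qquad \gamma=L^{-17},\qquad h=L^{53}.
\]
All implicit constants are absolute. Apart from Chernoff bounds, we use two published results.

\begin{theorem}[Molloy and Reed \cite{MR}]\label{thm:MR}
A linear $3$-uniform hypergraph of maximum degree at most $D$ has chromatic index at most $D+O(D^{2/3}\log^4D)$. In particular, $D+D^{3/4}$ colors suffice for large $D$.
\end{theorem}

\begin{theorem}[Gavinsky, Lovett, Saks and Srinivasan \cite{GLSS}]\label{thm:read}
Let $Y$ be a sum of $r$ indicators that are functions of independent random variables, each variable affecting at most three of the indicators. Then $\Pr[|Y-\mathbb EY|\ge\lambda]\le2\exp(-2\lambda^2/(3r))$ for all $\lambda>0$.
\end{theorem}

\subsection{Algorithm Description}

\paragraph{Number of Phases.}
Let $d_0=\Delta$, $T_j=\lceil\gamma d_j\rceil$ and $d_{j+1}=d_j-T_j$. Let $J$ be the first index with $d_J<L^{70}$. Since $d_j\le ne^{-\gamma j}$, we have $J\le L^{18}$. Also $d_J\ge L^{70}/2$. Phase $j$, for $0\le j<J$, consists of $T_j\ge L^{53}$ \emph{steps}, and each step creates one color class.

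\paragraph{Initialization.}
Give the edges independent uniform labels in $[0,1]$. Let $P_j$ be the set of edges with label at most $d_j/(2\Delta)$, and let $Q_j=P_j\setminus P_{j+1}$. Then $Q_j$ contains each edge independently with probability $p_j=T_j/(2\Delta)$. Put $m_j=\lceil L^{16}/p_j\rceil$, so that
\begin{equation}\label{eq:m}
L^{16}\le p_jm_j\le2L^{16}\qquad\text{and}\qquad m_j\le3nL^{-37}.
\end{equation}
We fix labels that satisfy the next lemma, which is proved in the Appendix.

\begin{lemma}\label{lem:layers}
The labels can be chosen so that the following hold.
\begin{enumerate}[label=(\alph*),nosep]
\item Every vertex has degree $(1\pm\gamma)d_j/2$ in $P_j$ for $j\le J$, and degree $(1\pm\kappa)T_j/2$ in $Q_j$ for $j<J$.
\item If $j<J$, $i\ne i'$, and $X\subseteq V_i$, $Y\subseteq V_{i'}$ have size at least $m_j$, then
\[
\tfrac12p_j|X||Y|\le e_{Q_j}(X,Y)\le2p_j|X||Y|.
\]
\end{enumerate}
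\end{lemma}

\paragraph{Subroutines.}
In a step of phase $j$, the \emph{bulk} $G$ is the set of uncolored edges outside $P_j$, and $Q'$ is the set of uncolored edges of $Q_j$.
\begin{itemize}[nosep]
\item \texttt{BaseMatching} selects seeds in $Q'$ and a matching $M_G\subseteq G$. The vertices not covered by $M_G$ are \emph{exposed} in this step.
\item \texttt{Augment} produces a matching $M\subseteq M_G\cup Q'$. The vertices of the edges in $M_G\setminus M$ are \emph{disturbed} in this step. A vertex is \emph{worn} if it was disturbed in at least $\kappa T_j/2$ earlier steps of the phase.
\item \texttt{Rebalance} recolors edges until every vertex misses at most $h$ colors.
\end{itemize}

\begin{center}
\fbox{\begin{minipage}{0.92\textwidth}
\textbf{Algorithm 1.} Start with all edges uncolored.
\begin{enumerate}[nosep]
\item For $j=0,\dots,J-1$:
\begin{enumerate}[nosep]
\item Repeat $T_j$ times. Run \texttt{BaseMatching}, then run \texttt{Augment} without disturbing a worn vertex, and give $M$ a new color. If some vertex has been exposed in more than $\kappa T_j/4$ steps of this phase, return \texttt{fail}.
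\item Run \texttt{Rebalance}.
\end{enumerate}
\item Color the remaining edges with new colors, using Theorem~\ref{thm:MR}.
\end{enumerate}
\end{minipage}}
\end{center}

The guarantees of the subroutines are as follows. They are proved in Sections~\ref{sec:class} and~\ref{sec:rebalance}.

\begin{proposition}\label{prop:step}
Fix $j<J$. Let $G\subseteq H\setminus P_j$ have all degrees $(1\pm5\gamma)d_j/2$. Let $Q'\subseteq Q_j$ be such that each vertex lies in at most $\kappa T_j$ edges of $Q_j\setminus Q'$. Let $Z$ be a set of at most $n/L$ vertices. Then there are random matchings $M_G\subseteq G$ and $M\subseteq M_G\cup Q'$ such that:
\begin{enumerate}[label=(\alph*),nosep]
\item each vertex is exposed with probability at most $3\eta$;
\item in every outcome, at most $39nL^{-15}$ vertices are disturbed, and none of them is in $Z$;
\item in every outcome, $M$ has at most $37Lm_j$ holes.
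\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:rebalance}
Fix $j<J$ and a proper partial coloring with $t=\Delta-d_{j+1}$ colors that leaves $P_{j+1}$ uncolored. Put $\Phi=\sum_v\max\{\miss(v)-h,0\}$. Suppose that $\miss(v)\le t/2$ for all $v$, and that $\sum_v\miss(v)+9\Phi\le1480L^{35}n$. Then there is a proper partial coloring with the same colors that leaves $P_{j+1}$ uncolored, has $\miss(v)\le h$ for all $v$, and has at most $9\Phi$ more misses in total.
\end{proposition}

\subsection{Probability of Failure}

Let $B=148L^{17}n$. The following invariant says that a phase inherits almost no imbalance.

\begin{definition}
Invariant $\mathcal I_j$ holds if the current coloring is proper, has $\Delta-d_j$ colors, leaves $P_j$ uncolored, and satisfies $\max_v\miss(v)\le h$ and $\sum_v\miss(v)\le10jB$.
\end{definition}

\begin{lemma}\label{lem:phase}
If $\mathcal I_j$ holds at the start of phase $j$, then the phase fails with probability at most $n^{-2}$, and otherwise ends with $\mathcal I_{j+1}$.
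\end{lemma}

\begin{proof}
We drop the index $j$ from $d_j,T_j,p_j,m_j$. We first check, by induction on the steps, that Proposition~\ref{prop:step} applies as long as the phase has not failed, with $Z$ the set of worn vertices.

At the start of the phase all uncolored degrees lie in $[d,d+h]$, and $h\le\gamma d$. A vertex loses at most $T\le2\gamma d$ edges during the phase. By Lemma~\ref{lem:layers}(a), the degrees in $G$ therefore stay within $(1\pm5\gamma)d/2$.

Each vertex has been exposed at most $\kappa T/4$ times. It has been disturbed at most $\kappa T/2+1$ times, because worn vertices are left alone. A vertex that is neither exposed nor disturbed in a step is covered by a bulk edge in that step. Hence each vertex lies in at most $\kappa T$ colored edges of $Q_j$, and it misses at most $\kappa T$ colors of this phase. Finally, part (b) for the earlier steps gives
\[
|Z|\le\frac{T\cdot39nL^{-15}}{\kappa T/2}=78nL^{-7}\le n/L.
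\]

So the proposition applies. By part (a), the number of exposures of a vertex is stochastically dominated by $\mathrm{Bin}(T,3\eta)$. Since $\kappa/4\ge18\eta$, it exceeds $\kappa T/4$ with probability at most $2^{-\kappa T/4}$. As $\kappa T\ge L^{45}$, a union bound over the vertices gives the claimed failure probability.

Suppose the phase does not fail. It has colored no edge of $P_{j+1}$. By part (c) and \eqref{eq:m}, it has created at most $37LmT=74L\Delta pm\le B$ new misses. No vertex was above $h$ before the phase, so $\Phi\le B$. Consequently
\[
\sum_v\miss(v)+9\Phi\le10(j+1)B\le1480L^{35}n.
\]
The number of colors is now $t\ge T_0\ge T$, and $T_0\ge nL^{-17}/3$. Hence $\miss(v)\le h+\kappa T\le t/2$ for every $v$. Proposition~\ref{prop:rebalance} now yields $\mathcal I_{j+1}$.
\end{proof}

\section{Building a Color Class}\label{sec:class}

This section proves Proposition~\ref{prop:step}. We fix $G,Q',Z$ as in its statement and write $d,T,p,m,Q$ without the index $j$. Put
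\[
s=\lceil n/L^2\rceil,\qquad g=6L+3,\qquad k=pm.
\]
All degrees in $Q'$ are $(1\pm3\kappa)T/2$. Suppose that $X,Y$ are as in Lemma~\ref{lem:layers}(b) and that one of them has size at least $s/12$. Then
\begin{equation}\label{eq:robust}
e_{Q'}(X,Y)\ge\tfrac12p|X||Y|-2\kappa T\min\{|X|,|Y|\}\ge\tfrac13p|X||Y|,
\end{equation}
because $T\le2pn$ and $\kappa n=o(s)$.

\subsection{\texttt{BaseMatching}}

Each edge of $Q'$ independently becomes a \emph{seed} with probability $\sigma=2\eta/T$. Each seed independently receives a uniform \emph{class} in $\{1,\dots,g\}$. A seed is \emph{isolated} if it meets no other seed. Let $W$ be the set of vertices lying in seeds.

For $U\subseteq V_3$, and $X\subseteq V_1$ or $X\subseteq V_2$, define
\[
N_U(X)=\{w:\{x,u,w\}\in Q'\text{ for some }x\in X,\ u\in U\}.
\]
This set lies in $V_2$ in the first case and in $V_1$ in the second.

\paragraph{\textit{Example.}}
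Let $H$ be the multiplication table of a group, and let $X$ and $U$ lie in a subgroup. Then $N_U(X)$ lies in the same subgroup, so edges through $U$ need not expand at all. The seeds provide a way out. A sparse random set of edges cannot join \emph{every} two large sets, but it does join every two sets of the form $N_U(X)$, because these contain large subsets with short descriptions.

\begin{lemma}\label{lem:join}
There is a constant $c>0$ such that the following holds with probability $1-o(1)$. For every class $i$, all $U,U'\subseteq V_3$ of size $m$, and all $X\subseteq V_1$, $Y\subseteq V_2$ of size at least $s$, at least $cnL^{-14}$ seeds of class $i$ contain two distinct vertices $b\in N_U(X)$ and $a\in N_{U'}(Y)$.
\end{lemma}

\begin{proof}
\textbf{Step 1: Short descriptions.}
Given $U$ and $X$, start with $X_0=\emptyset$. While some $x\in X$ has $|N_U(\{x\})\setminus N_U(X_0)|\ge k/6$, add it to $X_0$. At the end $|X_0|\le6n/k$. Put $S=N_U(X_0)\subseteq N_U(X)$.

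By linearity and \eqref{eq:robust}, we have $\sum_{x\in X}|N_U(\{x\})|=e_{Q'}(X,U)\ge k|X|/3$. Each $x$ contributes fewer than $k/6$ vertices outside $S$. Therefore
\[
\frac{ks}{6}\le\sum_{x\in X}|N_U(\{x\})\cap S|\le e_Q(S,U)\le2k\max\{|S|,m\}.
\]
The middle inequality holds because a pair $(w,u)$ determines $x$. The last one is Lemma~\ref{lem:layers}(b), applied after enlarging $S$ to size $m$ if necessary. Since $m<s/12$, we get $|S|\ge s/12$.

The set $S$ is determined by $(U,X_0)$ and does not depend on the seeds. By \eqref{eq:m}, it belongs to a fixed family of at most $(n+1)^{m+6n/k}=\exp(O(nL^{-15}))$ sets. The same argument gives a set $S'\subseteq N_{U'}(Y)$, of size at least $s/12$, from a family of the same size.

\textbf{Step 2: Union bound.}
Fix such $S,S'$ and a class $i$. An edge accounts for at most six ordered pairs. So by \eqref{eq:robust}, $\Omega(ps^2)$ edges of $Q'$ contain distinct vertices $b\in S$ and $a\in S'$. Each is a seed of class $i$ independently with probability $\sigma/g$. The expected number of these seeds is
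\[
\Omega\!\left(\frac{\sigma ps^2}{g}\right)=\Omega\!\left(\frac{\eta s^2}{g\Delta}\right)=\Omega(nL^{-14}).
\]
Their number is below half its mean with probability $\exp(-\Omega(nL^{-14}))$. This beats the number of choices of $S$, $S'$ and $i$.
\end{proof}

\begin{lemma}\label{lem:base}
There is a random choice of seeds, classes and a matching $M_G\subseteq G$ avoiding $W$, such that each vertex is exposed with probability at most $3\eta$ and every outcome satisfies the following. Here $M_0$ is the union of $M_G$ and the isolated seeds.
\begin{enumerate}[label=(\roman*),nosep]
\item The conclusion of Lemma~\ref{lem:join} holds.
\item At most $nL^{-16}$ seeds are not isolated, and $M_0$ has at most $nL^{-16}$ holes.
\item At most $n/L$ vertices are exposed.
\end{enumerate}
\end{lemma}

\begin{proof}
Sample the seeds as above. For a vertex $v$, let $D(v)$ count the edges $\{v,x,y\}\in G$ with $x,y\notin W$. For any edge $\{v,x,y\}\in G$, no edge of $Q'$ contains both $x$ and $y$. Since $\eta\kappa=\gamma$, it follows that
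\[
\Pr[x,y\notin W]=(1-\sigma)^{(1\pm3\kappa)T}=(1\pm O(\gamma))e^{-2\eta}.
\]
The pairs $\{x,y\}$ for a fixed $v$ are disjoint, so an edge of $Q'$ meets at most three of them. Apply Theorem~\ref{thm:read} with $\lambda=\gamma d$, and note that $\gamma^2d\ge L^{36}$. With probability at least $1-n^{-2}$, every vertex satisfies
\[
D(v)=(1\pm O(\gamma))D^*,\qquad\text{where }D^*=e^{-2\eta}d/2.
\]
If this event fails, put $M_G=\emptyset$.

Otherwise, consider the edges of $G$ that avoid $W$. Each $v\notin W$ lies in exactly $D(v)$ of them. As $(D^*)^{-1/4}=O(\gamma)$, Theorem~\ref{thm:MR} colors these edges properly with $(1+O(\gamma))D^*$ colors. Let $M_G$ be a uniformly random color class. It covers each $v\notin W$ with probability $1-O(\gamma)$.

Overall, a vertex is exposed with probability at most $(1+3\kappa)\eta+O(\gamma)\le2\eta$. The expected number of non-isolated seeds is at most $|Q'|\cdot\sigma\cdot3T\sigma=O(\eta^2n)$. So the expected number of holes of $M_0$ is $O(\gamma n)$. By Markov's inequality and Lemma~\ref{lem:join}, (i)--(iii) hold together with probability $1-o(1)$. Conditioning on this event raises each exposure probability to at most $3\eta$.
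\end{proof}

\subsection{\texttt{Augment}}

Fix an outcome of Lemma~\ref{lem:base}. The rest of this section is deterministic. Call a matching $M\subseteq M_G\cup Q'$ \emph{close} if $|M_0\setminus M|\le13nL^{-15}$. By (ii), a close matching contains all but $O(nL^{-15})$ seeds.

\begin{definition}
A \emph{kit} for $M$ consists of:
\begin{itemize}[nosep]
\item a list of $2L+1$ distinct seed classes;
\item pairwise disjoint \emph{pools} $U_i,U_i'\subseteq V_3$ for $1\le i\le2L+1$, each consisting of $m$ holes of $M$;
\item pairwise disjoint sets $R_1,\dots,R_{2L}\subseteq M\cap M_G$, each consisting of $6s$ edges called \emph{relays}.
\end{itemize}
In each relay $e$ we fix distinct vertices $a(e)\in V_1$ and $b(e)\in V_2$. An \emph{$i$-hop} from $x\in V_1$ to $y\in V_2$ is a pair of edges
\[
\{x,b,u\},\ \{a,y,u'\}\in Q',
\]
where $u\in U_i$, $u'\in U'_i$, and $a,b$ are distinct vertices of a seed that belongs to $M$ and to the $i$-th class of the list.

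A \emph{link} from $x$ to $y$ consists of relays $e_i\in R_i$ for $1\le i\le2L$, together with a $1$-hop from $x$ to $b(e_1)$, an $i$-hop from $a(e_{i-1})$ to $b(e_i)$ for each $2\le i\le2L$, and a $(2L+1)$-hop from $a(e_{2L})$ to $y$.
\end{definition}

Suppose that $x\ne y$ lie outside the pools, seeds and relays of a link. Then its $4L+2$ hop edges are pairwise disjoint. Indeed, its seeds have different classes, its relays come from different sets $R_i$, all of these are edges of the matching $M$, and the pools are disjoint sets of holes. If $x$ and $y$ are uncovered, we can \emph{switch} the link: delete its $2L+1$ seeds and $2L$ relays, and insert its hop edges. This gains one edge.

The next proof uses the standard device of discarding a largest non-expanding set; see, e.g.,~\cite{Kri}.

\begin{lemma}\label{lem:link}
For every kit of a close matching there is a set $E$ of fewer than $2s$ vertices such that every $x\in V_1\setminus E$ has a link to every $y\in V_2\setminus E$.
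\end{lemma}

\begin{proof}
Form a directed graph whose layers $0,1,\dots,2L+1$ are $V_1,R_1,\dots,R_{2L},V_2$. Put $a(x)=x$ in the first layer and $b(y)=y$ in the last. Draw an arc from $z$ in layer $i-1$ to $z'$ in layer $i$ if there is an $i$-hop from $a(z)$ to $b(z')$. Links correspond to paths through all the layers.

Only $O(nL^{-15})$ seeds are missing from $M$, which is fewer than $cnL^{-14}$. So Lemma~\ref{lem:base}(i) gives
\begin{equation}\label{eq:joined}
\text{any two sets of size $s$ in consecutive layers are joined by an arc.}
\end{equation}

Write $\Gamma$ for the out-neighborhood. Let $A_L=\emptyset$. For $i=L-1,\dots,0$, let $A_i$ be a largest subset of layer $i$ such that
\[
|A_i|\le2s\qquad\text{and}\qquad|\Gamma(A_i)\setminus A_{i+1}|\le2|A_i|.
\]
We claim that $|A_i|<s$, by downward induction. Otherwise, by \eqref{eq:joined}, $\Gamma(A_i)$ omits fewer than $s$ of the $6s$ elements of layer $i+1$. Then $|\Gamma(A_i)\setminus A_{i+1}|>4s\ge2|A_i|$, a contradiction.

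Now let $X$ be a nonempty subset of layer $i$ that avoids $A_i$ and has size at most $s$. By maximality, $|\Gamma(X\cup A_i)\setminus A_{i+1}|>2|X|+2|A_i|$. Hence $|\Gamma(X)\setminus A_{i+1}|>2|X|$. It follows by induction that every $x\notin A_0$ reaches at least $\min\{2^i,s\}$ elements of layer $i$ outside $A_i$. Since $2^L\ge s$, it reaches at least $s$ elements of layer $L$.

Reversing the arcs gives a set $A'_0\subseteq V_2$ of size less than $s$ such that every $y\notin A'_0$ is reached from at least $s$ elements of layer $L+1$. Apply \eqref{eq:joined} to layers $L$ and $L+1$, and take $E=A_0\cup A_0'$.
\end{proof}

The holes of $M$ might all lie in $E$. We therefore first trade two holes for better placed ones, and then use three links.

\begin{lemma}\label{lem:augment}
Let $M$ be a close matching with more than $37Lm$ holes. Then there is a matching $M'\subseteq M\cup Q'$ with $|M'|=|M|+1$ and $|M\setminus M'|\le13L$, such that no edge of $(M\setminus M')\cap M_G$ meets $Z$.
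\end{lemma}

\begin{proof}
\textbf{Step 1: Three kits.}
Let $R$ be the set of edges of $M\cap M_G$ that avoid $Z$. The number of vertices not covered by $R$ is at most $n/L+39nL^{-15}+3|Z|=o(n)$.

In a Latin square the three parts have equally many holes. So in both settings we can choose pairwise disjoint sets of $m$ holes each: $2g$ pools in $V_3$, a set $X\subseteq V_1$, and a set $Y\subseteq V_2$. Build three kits with disjoint lists of classes, disjoint pools, and disjoint sets of relays taken from $R$. This needs only $36Ls=o(n)$ relays.

Let $R^*$ consist of the edges of $R$ that are not relays and avoid the three sets $E$ of Lemma~\ref{lem:link}. The set $F$ of vertices not covered by $R^*$ has size $o(n)$.

\textbf{Step 2: Two opening moves.}
There are at least $mT/3$ pairs $(x,e)$ with $x\in X$ and $x\in e\in Q'$. By Lemma~\ref{lem:layers}(b), the number of these in which $e\setminus\{x\}$ meets $F$ is at most
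\[
e_Q(X,F\cap V_2)+e_Q(X,F\cap V_3)\le4pm\max\{|F|,m\}=o(mT).
\]
So there is an edge $\{x,b_1,c_2\}\in Q'$ with $x\in X$, $b_1\in V_2\setminus F$ and $c_2\in V_3\setminus F$. By linearity, $b_1$ and $c_2$ lie in different edges of $R^*$. Call these $f_1$ and $f_2$.

Add the vertices of $f_1,f_2$ to $F$ and repeat the argument for $Y$. This gives an edge $\{a_3,y,c_4\}\in Q'$ with $y\in Y$, where $a_3\in V_1$ and $c_4\in V_3$ lie in two further edges $f_3,f_4\in R^*$. Name the remaining vertices so that $f_i=\{a_i,b_i,c_i\}$ with $a_i\in V_1$, $b_i\in V_2$ and $c_i\in V_3$.

Delete $f_1,\dots,f_4$ and insert $\{x,b_1,c_2\}$ and $\{a_3,y,c_4\}$. This loses two edges and leaves $a_1,a_2,a_4,b_2,b_3,b_4$ uncovered.

\textbf{Step 3: Three links.}
These six vertices are distinct. They avoid the sets $E$, the pools, the relays and the seeds in $M$. By Lemma~\ref{lem:link}, the three kits provide links from $a_1$ to $b_3$, from $a_2$ to $b_2$, and from $a_4$ to $b_4$. The links share no pool, seed or relay, and they avoid the two edges inserted in Step 2. Switching all three gains three edges.

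The net gain is one edge. We deleted $4+3(4L+1)\le13L$ edges, and those from $M_G$ all belong to $R$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Take $M_G$ and $M_0$ from Lemma~\ref{lem:base}, which gives (a). Starting from $M_0$, apply Lemma~\ref{lem:augment} while there are more than $37Lm$ holes. Each application removes three holes, so there are at most $nL^{-16}$ applications. In total they delete at most $13nL^{-15}$ edges. The matching therefore stays close throughout, and (b) and (c) follow.
\end{proof}

\section{Latin Squares and Steiner Triple Systems}

It remains to show how the imbalance of a phase is cancelled, and to count the colors.

\subsection{\texttt{Rebalance}}\label{sec:rebalance}

\begin{proof}[Proof of Proposition~\ref{prop:rebalance}]
Suppose that $\miss(v)>h$. Choose a color $\alpha$ absent at $v$. The vertex $v$ lies in at least $d_{j+1}$ uncolored edges, which is more than its degree in $P_{j+1}$. So we can also choose an uncolored edge $e=\{v,y,z\}\notin P_{j+1}$.

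\textbf{Step 1: The move.}
Let $\beta$ be a color present at $v$, say on the edge $f=\{v,y',z'\}$. By linearity, $e\cap f=\{v\}$. The \emph{$\beta$-move} does the following:
\begin{itemize}[nosep]
\item uncolor the $\alpha$-edges through $y'$ and $z'$, and the $\beta$-edges through $y$ and $z$, where they exist;
\item recolor $f$ with $\alpha$, and color $e$ with $\beta$.
\end{itemize}
The coloring stays proper, and $P_{j+1}$ stays uncolored. No edge through $v$ is uncolored by the move, so $\miss(v)$ drops by one. At most four edges lose their color and one gains a color, so the total number of misses rises by at most $9$.

Call a vertex \emph{affected} if it lies in one of the removed $\alpha$-edges, or if it is not $y$ or $z$ and lies in one of the removed $\beta$-edges. An affected vertex gains at most two misses. No other vertex gains any, since $e$ compensates $y$ and $z$ for their $\beta$-edges.

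\textbf{Step 2: Choosing $\beta$.}
A given vertex $w$ is affected for at most five values of $\beta$. Indeed, $w$ lies in at most one $\alpha$-edge. Each of the three vertices of that edge shares at most one edge with $v$, which accounts for three values. The edges through $\{w,y\}$ and $\{w,z\}$ account for the other two.

Call $w$ \emph{heavy} if $\miss(w)\ge h-1$. While the total number of misses is at most $1480L^{35}n$, there are $O(nL^{-18})$ heavy vertices. On the other hand, at least $t/2\ge nL^{-17}/6$ colors are present at $v$. So some $\beta$-move affects no heavy vertex, and we perform it.

\textbf{Step 3: Termination.}
After the move every affected vertex has at most $h$ misses. Thus the condition $\max_w\miss(w)\le t/2$ is preserved, and $\Phi$ drops by at least one. In particular, $\sum_w\miss(w)+9\Phi$ does not increase, so Step 2 continues to apply. After at most $\Phi$ moves no vertex is above $h$, and at most $9\Phi$ misses have been added.
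\end{proof}

\subsection{Cost Analysis}

\paragraph{Putting Everything Together.}

\begin{proof}[Proof of Theorems~\ref{thm:latin} and~\ref{thm:sts}]
The empty coloring satisfies $\mathcal I_0$. By Lemma~\ref{lem:phase}, with probability at least $1-Jn^{-2}>0$ no phase fails and $\mathcal I_J$ holds. In that event the colors come from two sources.
\begin{itemize}
\item \textbf{The phases.} Together they use $\Delta-d_J$ colors.
\item \textbf{The remaining edges.} By $\mathcal I_J$, they form a linear hypergraph of maximum degree at most $d_J+h\le2L^{70}$. Theorem~\ref{thm:MR} colors it with at most $d_J+h+(2L^{70})^{3/4}\le d_J+2h$ colors.
\end{itemize}
Hence $\chi'(H)\le\Delta+2\lceil\log_2n\rceil^{53}$ for all sufficiently large $n$. Substituting $\Delta=n$ and $\Delta=(n-1)/2$ gives the two theorems.
\end{proof}

\section{Conclusion and Open Directions}

A hierarchy of shrinking backyards, rebalanced after every phase, colors every Latin square and every Steiner triple system with only polylogarithmically many colors beyond the degree. The main open question is whether a constant suffices, as conjectured. Since a constant excess yields a matching with $O(1)$ holes, a proof may well need ideas of the strength of~\cite{Mon}.

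Two other questions seem natural. Does a polylogarithmic error term hold for all linear $3$-uniform hypergraphs, where the expansion in Lemma~\ref{lem:layers}(b) is unavailable? Does it hold for Steiner systems with blocks of size four or more, where a single pool vertex no longer suffices to complete a hop edge?

\appendix
\section{Deferred Proofs}

\subsection{Proof of Lemma~\ref{lem:layers}}

\begin{proof}
We show that random labels work with probability $1-o(1)$.

For (a), the degrees of a vertex in $P_j$ and $Q_j$ are binomial with means $d_j/2$ and $T_j/2$. By Chernoff's bound, they leave the stated ranges with probabilities at most $2\exp(-\gamma^2d_j/6)$ and $2\exp(-\kappa^2T_j/6)$. Both exponents are $\Omega(L^{36})$ in absolute value, and there are at most $6n(J+1)$ such events.

For (b), fix $j$, $i\ne i'$, and sets $X,Y$ of sizes $a,b\ge m_j$. Then $e_{Q_j}(X,Y)$ is a sum of independent variables with values in $[0,6]$, one for each edge of $H$. Its mean is
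\[
\mu=p_j(ab-|X\cap Y|)\in\left[\tfrac34p_jab,\ p_jab\right].
\]
By \eqref{eq:m}, $\mu\ge\frac34p_jm_j\max\{a,b\}\ge\frac38L^{16}(a+b)$. The sum deviates from $\mu$ by more than $\mu/3$ with probability at most
\[
2\exp(-\mu/162)\le2\exp\!\left(-L^{16}(a+b)/500\right).
\]
If it does not deviate in this way, it lies in the range claimed in (b). There are at most $n^{a+b}$ choices of $X$ and $Y$ with these sizes. Summing over $a,b,i,i'$ and $j$ gives a total failure probability of $o(1)$.
\end{proof}

\end{document}
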